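\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Roman{thmi}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\wid}{wid}

\begin{document}

\title[Thickness, divergence, and cut-points]{Thickness, divergence, and cut-points in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely presented groups have no gap between linear and quadratic divergence. Every computable function $f$ with $r\leq f(r)\leq r^2$ and $f(r)/r$ nondecreasing is the divergence of a finitely presented group which is thick of order at most one.

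The same construction separates the standard weak forms of negative curvature. We obtain four one-ended finitely presented groups. The first has a Morse element but is not acylindrically hyperbolic. The second has a Morse geodesic but no Morse element. The third has cut-points in all of its asymptotic cones but no Morse geodesic. The fourth has cut-points in some of its asymptotic cones and not in others.
\end{abstract}

\maketitle

\section*{Introduction}

Divergence was introduced as a quasi-isometry invariant by Gersten \cite{Ger}, following Gromov \cite{Gro}. It measures how long a path between two points at distance $r$ must be if it is to avoid a ball between them of radius comparable to $r$. A group has linear divergence exactly when it is \emph{wide}, meaning that none of its asymptotic cones has a cut-point \cite{DMS}. The basic example is a direct product of two infinite groups.

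The main source of upper bounds on divergence is \emph{thickness}, due to Behrstock--Dru\c{t}u--Mosher \cite{BDM}. Roughly, a group is thick of order at most one if it is covered by wide pieces, any two of which are linked by a chain of pieces with unbounded overlaps. Higher orders are defined inductively, and strong thickness of order $n$ bounds the divergence by $r^{n+1}$ \cite{BD}. Behrstock--Hagen--Sisto \cite{BHS} showed that every thick right-angled Coxeter group is built from products by two moves: adjoining a generator along an infinite subgroup, and gluing two thick groups along an infinite subgroup. Among right-angled Coxeter groups the divergence is linear when the whole group is a product of two infinite groups, and is otherwise at least quadratic. The same gap holds for all Coxeter groups \cite{DNST}.

In this paper we ask whether this gap, and the rigidity that accompanies it, is a consequence of finite presentability. Olshanskii--Osin--Sapir \cite{OOS} constructed groups whose divergence is neither linear nor at least quadratic, but these are infinitely presented. Brady--Tran \cite{BT} constructed finitely presented groups with divergence $r^\alpha$ for a dense set of $\alpha\in[2,\infty)$. Some of their groups contain a geodesic whose divergence is strictly between linear and quadratic, but these also contain a geodesic of quadratic divergence. We fill in the remaining range.

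\begin{thmi}[No gap between linear and quadratic divergence]\label{thmi:div}
Let $f\colon\N\to\R$ be a computable function such that $r\leq f(r)\leq r^2$ and $f(r)/r$ is nondecreasing. Then there is a one-ended finitely presented group, strongly thick of order at most $1$, whose divergence is equivalent to $f$.
\end{thmi}

Here \emph{computable} means that the values can be computed to any prescribed precision. Examples are $r^\alpha$ for every computable $\alpha\in[1,2]$, and functions equivalent to $r\log\log r$ or $r^2/\log r$. Together with \cite{BT}, this shows that the divergence exponents of finitely presented groups are dense in $[1,\infty)$. Behrstock--Dru\c{t}u asked whether a group which is thick of order $n$ must have divergence $r^{n+1}$ \cite[Question~1.2]{BD}. Brady--Tran answered this negatively for $n\geq2$, and Theorem~\ref{thmi:div} does so for $n=1$. For the exponent $3/2$ we also give an example with three generators and three relations (Proposition~\ref{prop:heis}).

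\subsection*{Cut-points and Morse geodesics}
Consider the following properties of an infinite finitely generated group $G$.
\begin{enumerate}[(A)]
\item $G$ is acylindrically hyperbolic.
\item $G$ contains a Morse element.
\item $G$ contains a bi-infinite Morse geodesic.
\item Every asymptotic cone of $G$ has a cut-point.
\item Some asymptotic cone of $G$ has a cut-point, i.e., $G$ is not wide.
\end{enumerate}
Each implies the next; see \cite{Sis} for the first implication and \cite{DMS} for the third. Converse statements are coarse forms of rank rigidity; see the discussion in \cite[Section~3]{BD}. Such converses hold in the CAT(0) setting \cite{KR,PSZ}, and have recently been studied in greater generality under the name \emph{weak rank rigidity} \cite{DSZ}. Infinitely presented groups can behave differently. There are Tarski monsters with Morse elements and groups satisfying (E) but not (D) \cite{OOS}, and there are torsion groups with Morse geodesics \cite{Fink}. Apart from the virtually cyclic groups, which satisfy (B) but not (A), we know of no earlier finitely presented counterexample to any of the four converses.

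\begin{thmi}[The five properties are distinct]\label{thmi:sep}
There are one-ended finitely presented groups $G_1,\dots,G_4$, each strongly thick of order $1$, such that:
\begin{enumerate}
\item $G_1$ contains a Morse element, but is not acylindrically hyperbolic;
\item $G_2$ contains a Morse geodesic, but no Morse element;
\item every asymptotic cone of $G_3$ has a cut-point, but $G_3$ contains no Morse quasigeodesic;
\item some asymptotic cones of $G_4$ have cut-points, and others have none.
\end{enumerate}
\end{thmi}

In the language of \cite{BDM}, the group $G_4$ is unconstricted but not wide. In particular it has two non-homeomorphic asymptotic cones; for an earlier finitely presented group with the latter property, see \cite{OS}.

\subsection*{The construction}
Our construction resembles the recipe for thickness from \cite{BHS}: start with a product of two infinite groups, and adjoin generators along infinite subgroups. A detour in the resulting group passes from one product region to the next through their overlaps. For thickness it matters only that the overlaps are infinite. We keep track, separately at each scale $2^k$, of which chains of product regions have a common overlap at that scale. It turns out that this can be prescribed independently for each $k$.

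Several ingredients are borrowed. The overlaps lie in the centers of groups of the kind introduced by P.~Hall \cite{Hall}. Central elements were used to remove cut-points in \cite{DS}, and to remove them at selected scales in \cite{OOS}. Finite presentability comes from Olshanskii's embedding theorem \cite{Ol} and Higman's rope trick \cite{Hig}. We arrange the latter so as to preserve both centrality and lengths; embeddings preserving the center were constructed by Ould Houcine \cite{OH}. Our lower bounds add up the costs of crossing successive edge spaces, as in \cite{BD,BT}. Finally, $G_3$ relies on quantitative differentiation, as in \cite{BJLPS,EFW}.

\subsection*{Outline}
Section~\ref{sec:prelim} contains background. In Section~\ref{sec:groups} we construct the groups, and in Section~\ref{sec:detours} we bound the lengths of detours in them. Theorem~\ref{thmi:div} is proved in Section~\ref{sec:div} and Theorem~\ref{thmi:sep} in Section~\ref{sec:sep}.

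\section{Preliminaries}\label{sec:prelim}

A finitely generated group carries a word metric $d$ and word length $|\cdot|$. Paths are edge paths in the Cayley graph, and $|\sigma|$ denotes the length of a path $\sigma$. We say that $\sigma$ \emph{stays $\rho$ away from $c$} if all its vertices are at distance at least $\rho$ from $c$.

\subsection{Background on divergence and thickness}
For nondecreasing functions, $f\preccurlyeq g$ means that $f(r)\leq Cg(Cr+C)+Cr+C$ for some $C$ and all $r$, and $f\asymp g$ means that $f\preccurlyeq g\preccurlyeq f$.

\begin{defn}[Divergence]
Fix $0<\delta\leq\frac12$ and $\gamma\geq2$. Then $\Div(n)$ is the least $\ell$ with the following property: whenever $a,b,c\in G$ and $d(a,b)\leq n$, some path from $a$ to $b$ of length at most $\ell$ stays $\delta\, d(c,\{a,b\})-\gamma$ away from $c$.
\end{defn}

For one-ended $G$, the $\asymp$-class of $\Div$ is independent of $\delta$, $\gamma$ and the generating set \cite[Corollary~3.12]{DMS}. It is linear if and only if $G$ is wide \cite[Proposition~1.1]{DMS}.

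A group is \emph{strongly thick of order $0$} if it is wide. It is \emph{strongly thick of order at most $1$} if it is a tight network of uniformly wide subsets in the sense of \cite[Section~4]{BD}. We need only the following case, which is given by \cite[Proposition~4.4]{BD}: the fundamental group of a finite graph of groups with wide undistorted vertex groups and infinite finitely generated edge groups is strongly thick of order at most $1$. Our estimates use wide subgroups through the next lemma.

\begin{lem}[Detours in a wide coset]\label{lem:coset}
Let $B$ be a wide undistorted subgroup of $G$. There is $A\geq2$ such that, whenever $x,y$ lie in the same left coset of $B$ and $d(c,\{x,y\})\geq\rho$, some path from $x$ to $y$ of length at most $A\,d(x,y)$ stays $\rho/A-A$ away from $c$.
\end{lem}

\begin{proof}
We may assume that $x,y\in B$, and that the generators of $G$ include those of $B$, so that $d\leq d_B\leq Cd$ on $B$ for some $C\geq1$. If $d(c,B)\geq\rho/A$, use a geodesic of $B$. Otherwise choose $c'\in B$ with $d(c,c')<\rho/A$, so that $d_B(c',\{x,y\})\geq\rho/2$. Since $B$ has linear divergence, some path in $B$ from $x$ to $y$ of length $O(d(x,y))$ stays $\delta\rho/2-\gamma$ away from $c'$ in the metric $d_B$. In $G$, it stays $\delta\rho/(2C)-\gamma-\rho/A$ away from $c$. This suffices if $A$ is large.
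\end{proof}

\subsection{Background on Morse geodesics and cut-points}
A bi-infinite quasigeodesic is \emph{Morse} if every quasigeodesic with endpoints on it stays within a distance of it that depends only on the quasigeodesic constants. An element $g$ is \emph{Morse} if $n\mapsto g^n$ is a Morse quasigeodesic. Up to finite Hausdorff distance, we may take quasigeodesics to be edge paths $\xi\colon\Z\to G$.

\begin{defn}[Detour]
Let $C\geq1$. A \emph{$C$-detour of radius $n$} for $\xi$ at $t$ is a path from $\xi(t-n)$ to $\xi(t+n)$ of length at most $Cn$ which stays $n/C$ away from $\xi(t)$.
\end{defn}

\begin{prop}[{\cite[Proposition~3.24]{DMS}, \cite[Theorem~1.5]{ACGH}}]\label{prop:morse}
A quasigeodesic $\xi$ fails to be Morse if and only if, for some $C$, it has $C$-detours of arbitrarily large radius.
\end{prop}

An asymptotic cone of $G$ is an ultralimit of the spaces $(G,d/r_j)$, where $r_j\to\infty$. We may take the $r_j$ to be integers and the basepoints to be $1$. The following criteria are standard.

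\begin{lem}\label{lem:cones}
Let $\mathcal C$ be an asymptotic cone of $G$ with scaling sequence $(r_j)$.
\begin{enumerate}
\item Suppose there are bi-infinite geodesics $\xi_j$ with $\xi_j(0)=1$ such that, for each $C$, only finitely many $\xi_j$ have a $C$-detour of radius $r_j$ at $0$. Then $\mathcal C$ has a cut-point.
\item If $\Div(Cr_j)=O(r_j)$ for each fixed $C$, then $\mathcal C$ has no cut-point.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If the basepoint of $\mathcal C$ is not a cut-point, then its complement is path connected. Hence the limits of $\xi_j(-r_j)$ and $\xi_j(r_j)$ are joined by a path at distance at least $3\eta>0$ from the basepoint. Choose finitely many points along this path, with consecutive ones less than $\eta$ apart. Joining their representatives by geodesics gives $C$-detours, with $C$ fixed, for infinitely many $j$.

(2) Given distinct $a,b,c\in\mathcal C$, join representatives of $a$ and $b$ by the paths in the definition of $\Div$. These have length $O(r_j)$, and their ultralimit is a path from $a$ to $b$ which misses $c$.
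\end{proof}

\subsection{Two algebraic results}
We use the following theorems as stated.

\begin{thm}[Olshanskii \cite{Ol}]\label{thm:ol}
Every finitely generated recursively presented group is an undistorted subgroup of a finitely presented group.
\end{thm}

\begin{thm}[{Osin \cite[Corollary~1.5 and Section~7]{Osin}}]\label{thm:osin}
Let $G$ be acylindrically hyperbolic, and let $B\leq G$ be such that $B\cap gBg^{-1}$ is infinite for all $g\in G$. Then $B$ is acylindrically hyperbolic. In particular, $B$ is not a direct product of two infinite groups.
\end{thm}

\section{A family of thick groups}\label{sec:groups}

\begin{defn}[Schedule]
A \emph{schedule} is a computable sequence of integer triples $(p_k,q_k,m_k)$, $k\geq1$, with $(p_k,q_k)\neq(0,0)$ and $1\leq m_k\leq2^k$.
\end{defn}

Fix a schedule. We will associate to it a group $G$, a multiple HNN extension of a direct product $B=K\times P$, and prove the following.

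\begin{thm}\label{thm:group}
The group $G$ is finitely presented, one-ended, and strongly thick of order at most $1$. The subgroup $B$ is wide and undistorted.
\end{thm}

\subsection{The group $P$}
Let $V$ be the vector space over $\mathbb F_2$ with basis $z_{k,i}$, where $k\geq1$ and $i\in\Z$. Let $V_0$ be the span of the $z_{k,i}$ with $0\leq i<m_k$. The \emph{level} $\lev(z)$ of a nonzero $z\in V$ is the largest $2^k$ such that some $z_{k,i}$ occurs in $z$, and $\lev(0)=0$. Thus
\[
\lev(z+z')\leq\max\{\lev(z),\lev(z')\}.
\]
Define level-preserving automorphisms of $V$ by
\[
S_0=S_1=S_2=\mathrm{id},\qquad S_3z_{k,i}=z_{k,i+p_k},\qquad S_4z_{k,i}=z_{k,i+q_k}.
\]
Define $\zeta\colon\Z\to V_0$ by $\zeta(2^k+i)=z_{k,i}$ for $k\geq 1$ and $0\leq i<m_k$, and $\zeta(j)=0$ for all other $j$. This is unambiguous because $m_k\leq2^k$. Note that $\lev(\zeta(j))\leq|j|$.

Let $W=(\Z/2)\wr\Z$ be the lamplighter group. Its elements are pairs $\omega=(X,n)$, with $X\subset\Z$ finite and $n\in\Z$, multiplied by $(X,n)(X',n')=(X\triangle(n+X'),n+n')$. The \emph{width} $\wid(\omega)$ is the diameter of $X\cup\{0,n\}$. Set
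\[
\beta(X,X')=\sum_{i\in X,\ j\in X'}\zeta(i-j),\qquad \kappa\big((X,n),(X',n')\big)=\beta(X,n+X').
\]
Since $\beta$ is bilinear and translation invariant, $\kappa$ is a $2$-cocycle. Hence $W^5\times V$ is a group under
\[
\big((\omega_e),z\big)\big((\omega'_e),z'\big)=\Big((\omega_e\omega'_e),\ z+z'+\sum_{e=0}^4S_e\kappa(\omega_e,\omega'_e)\Big),
\]
and $V$ is central in it. Write $[\omega,z]_e$ for the element whose $e$-th $W$-coordinate is $\omega$, whose other $W$-coordinates are trivial, and whose $V$-coordinate is $z$. For $0\leq e\leq4$ let
\[
a_e=[(\{0\},0),0]_e,\qquad t_e=[(\emptyset,1),0]_e,\qquad H_e=\langle a_e,t_e\rangle,
\]
and let $P=\langle H_0,\dots,H_4\rangle$. Distinct $H_e$ commute. Since the schedule is computable, $P$ has solvable word problem. Define
\[
\big\|\big((\omega_e),z\big)\big\|=\max\{\wid(\omega_0),\dots,\wid(\omega_4),\lev(z)\}.
\]

\begin{lem}\label{lem:P}
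The following hold.
\begin{enumerate}
\item $\|hh'\|\leq\|h\|+\|h'\|$ for all $h,h'\in P$.
\item $H_e=\{[\omega,z]_e:\omega\in W,\ z\in S_eV_0\}$, and each $h\in H_e$ has length at most $20\|h\|+5$ in $a_e,t_e$.
\item Each $h\in P$ has length at most $100\|h\|+25$ in the generators of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\omega=(X,n)$ and $\omega'=(X',n')$. The sets $X\cup\{0,n\}$ and $n+(X'\cup\{0,n'\})$ both contain $n$, so their union has diameter at most $\wid(\omega)+\wid(\omega')$. This diameter bounds both $\wid(\omega\omega')$ and $\lev\kappa(\omega,\omega')$.

(2) The displayed set is a subgroup containing $a_e$ and $t_e$. Conversely, let $h=[\omega,z]_e$ belong to it, with $\omega=(X,n)$ and $\|h\|=\rho$. Multiply the elements $t_e^ia_et_e^{-i}$, $i\in X$, in increasing order, and then multiply by $t_e^n$. Since $\zeta$ vanishes on negative integers, the result is $[\omega,0]_e$. After free reduction this word has length at most $4\wid(\omega)+1$. Next, $z=S_e\sum_{j\in J}\zeta(j)$ for some $J\subset[1,2\rho]$. So $z$ is the commutator of $a_e$ and $[(J,0),0]_e$, and has length at most $16\rho+4$.

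(3) Each $S_eV_0$ is spanned by basis vectors. Hence $h=h_0\cdots h_4$ with $h_e\in H_e$ and $\|h_e\|\leq\|h\|$, and (2) applies.
\end{proof}

For $e=3,4$, the map
\[
\theta_e\colon H_0\to H_e,\qquad \theta_e[\omega,z]_0=[\omega,S_ez]_e,
\]
is an isomorphism preserving $\|\cdot\|$. For $e=1,2$, let $P_e$ be the subgroup generated by the four $H_{e'}$ with $e'\neq e$. It commutes with $H_e$.

\begin{lem}\label{lem:presP}
On the generators $a_e,t_e$, the group $P$ is presented by the relations of $P_1$, the relations of $P_2$, and the four relations saying that $a_1,t_1$ commute with $a_2,t_2$.
\end{lem}

\begin{proof}
These relations make generators with distinct indices commute. So a word representing $1$ in $P$ can be rewritten as $ww'$, where $w$ is a word in $a_1,t_1$ and $w'$ is a word in the generators of $P_1$. The $W$-coordinates of $w$ are trivial, so $w$ represents an element of $V_0\leq H_0$. A relation of $P_2$ therefore replaces $w$ by a word in $a_0,t_0$. What remains is a relation of $P_1$.
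\end{proof}

\subsection{The group $G$}
Let $F$ be free of rank $8$, and let $\psi_1\colon F\to P_1$ send a basis to the given generators. Exchanging the $W$-coordinates $1$ and $2$ is an automorphism of $P$. Composing it with $\psi_1$ gives $\psi_2\colon F\to P_2$, with the same kernel $R$. Let $\bar F$ be a second copy of $F$, and set
\[
L=\langle F,\bar F\mid w=\bar w\ \ (w\in R)\rangle.
\]
For $e=1,2$ there is a homomorphism $\varphi_e\colon L\to P_e$ which equals $\psi_e$ on $F$ and is trivial on $\bar F$.

The group $L$ is recursively presented. By Theorem~\ref{thm:ol} there are a finitely presented group $K\geq L$ and an integer $\Lambda\geq1$ with $|l|_L\leq\Lambda|l|_K$ for $l\in L$. By Lemma~\ref{lem:P}(1),
\begin{equation}\label{eq:phi}
\|\varphi_e(l)\|\leq\Lambda|l|_K.
\end{equation}
Let $B=K\times P$. Since $H_e$ commutes with $P_e$, the map
\[
\alpha_e\colon L\times H_e\to B,\qquad\alpha_e(l,h)=(l,\varphi_e(l)h)\qquad(e=1,2)
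\]
is an injective homomorphism.

\begin{defn}[The group of a schedule]
Let $G$ be the HNN extension of $B$ with stable letters $s_1,s_2,u,v$ and relations
\[
s_e^{-1}bs_e=\alpha_e(b)\quad(b\in L\times H_e),\qquad u^{-1}hu=\theta_3(h),\quad v^{-1}hv=\theta_4(h)\quad(h\in H_0).
\]
We generate $G$ by the generators of $K$, the generators of $P$, and the stable letters.
\end{defn}

The letters $s_1,s_2$ serve to make $G$ finitely presented. Since $V_0\leq H_0\cap H_1\cap H_2$, every generator other than $u$ and $v$ commutes with $V_0$, while
\begin{equation}\label{eq:shift}
u^{-1}z_{k,i}u=z_{k,i+p_k},\qquad v^{-1}z_{k,i}v=z_{k,i+q_k}\qquad(0\leq i<m_k).
\end{equation}
Extend $\|\cdot\|$ to a subadditive function on $B$ by $\|(y,h)\|=\max\{\Lambda|y|_K,\|h\|\}$.

\begin{lem}\label{lem:norm}
For every $b\in B$ we have $\|b\|\leq\Lambda|b|$, where $|b|$ is the word length in $G$.
\end{lem}

\begin{proof}
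We first check that $\alpha_e$ preserves $\|\cdot\|$. For $l\in L$ and $h\in H_e$, the elements $\varphi_e(l)$ and $h$ have their nontrivial $W$-coordinates in different positions. In their product these coordinates are unchanged, and the $V$-coordinates add. Hence
\[
\|\varphi_e(l)h\|\leq\max\{\|\varphi_e(l)\|,\|h\|\},\qquad\|h\|\leq\max\{\|\varphi_e(l)\|,\|\varphi_e(l)h\|\}.
\]
With \eqref{eq:phi}, this gives $\|\alpha_e(l,h)\|=\|(l,h)\|$. So all four isomorphisms defining $G$ preserve $\|\cdot\|$.

A geodesic word gives an expression $b=b_0x_1b_1\cdots x_nb_n$, where the $x_i$ are stable letters or their inverses, $b_i\in B$, and $\sum\|b_i\|\leq\Lambda|b|$. If $n>0$, Britton's lemma lets us replace some $x_ib_ix_{i+1}$ by the image of $b_i$ under one of the four isomorphisms or its inverse. We then merge this image with its neighbors. Neither step increases $\sum\|b_i\|$, and the lemma follows by induction on $n$.
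\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
\textbf{Finite presentation.} The associated subgroups are finitely generated. By Lemma~\ref{lem:presP}, $G$ is therefore presented by the relations of $P_1$ and $P_2$ together with the following finite set: the relations of $K$, the commutation of the generators of $K$ with those of $P$, the commutation of $a_1,t_1$ with $a_2,t_2$, and the stable letter relations for generators of the associated subgroups.

We derive the relations of $P_e$ from this finite set. Let $w\in R$. The relations of $K$ imply $w=\bar w$. Conjugation by $s_e$ fixes each basis element of $\bar F$, and multiplies each basis element of $F$ by the corresponding generator of $P_e$. As $K$ commutes with these generators, conjugating $w=\bar w$ gives $ww_e=\bar w$, where $w_e$ is the word $w$ written in the generators of $P_e$. Thus $w_e=1$, as required.

\textbf{Geometry.} The groups $K$ and $P$ are infinite, so $B$ is wide and one-ended. It is undistorted by Lemmas~\ref{lem:P}(3) and~\ref{lem:norm}. The edge groups are infinite and finitely generated, so $G$ is strongly thick of order at most $1$. Finally, a finite subset of $G$ meets finitely many cosets of $B$, each coset is one-ended, and cosets adjacent in the Bass--Serre tree are joined by infinitely many disjoint edges. Hence $G$ is one-ended.
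\end{proof}

\section{Detours}\label{sec:detours}

We keep the notation of Section~\ref{sec:groups}, and let $A$ be the constant of Lemma~\ref{lem:coset} for $B\leq G$. Let $\pi\colon G\to\Z^2$ be the homomorphism recording the exponent sums of $u$ and $v$. Let $\lambda_k(g)$ be the scalar product of $\pi(g)$ with $(p_k,q_k)$.

\begin{defn}[Narrow paths]
A path is \emph{$k$-narrow} if $|\lambda_k(g)-\lambda_k(g')|<m_k$ for any two of its vertices $g,g'$.
\end{defn}

We show that a detour at distance about $2^k$ costs about $2^k$ for each $k$-narrow piece of the path being avoided.

\subsection{Upper bounds}

\begin{lem}[Parallel copies]\label{lem:parallel}
Let $g_0,\dots,g_n$ be a $k$-narrow path. There are $i_0,\dots,i_n\in[0,m_k)$ such that $g_jz_{k,i_j}g_j^{-1}$ is independent of $j$. In particular, $g_0z_{k,i_0},\dots,g_nz_{k,i_n}$ is a path.
\end{lem}

\begin{proof}
Let $i_j=\lambda_k(g_j)-\min_l\lambda_k(g_l)$. Suppose that $j,j'$ are consecutive indices, in either order, and that $g_{j'}=g_jx$ for a generator $x$. Then $x^{-1}z_{k,i_j}x=z_{k,i_{j'}}$. For $x\in\{u,v\}$ this is \eqref{eq:shift}, and otherwise it holds because $x$ commutes with $V_0$. This proves the first assertion, which makes the new sequence a left translate of the old one.
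\end{proof}

\begin{prop}\label{prop:upper}
Let $\sigma$ be a path from $a$ to $b$, of length at most $n$, which is a concatenation of $N\geq1$ paths that are $k$-narrow. Suppose that $2^k\geq4\Lambda n$ and $d(c,\sigma)\leq n$, and let $\rho=d(c,\{a,b\})$. Then some path from $a$ to $b$ of length at most $51AN2^k$ stays $\rho/A-A$ away from $c$.
\end{prop}

\begin{proof}
Every vertex of $\sigma$ is within $2n$ of $c$, so $\rho\leq2n$. Replace each of the $N$ pieces by its parallel copy. By Lemma~\ref{lem:norm} we have $|z_{k,i}|\geq2^k/\Lambda\geq4n$, so the copies stay $2n$ away from $c$.

There remain $N+1$ gaps, including those at $a$ and $b$. The two ends of each gap lie in one coset of $B$ and are at least $\rho$ from $c$. By Lemma~\ref{lem:P}(2) they are at most $25\cdot2^k$ apart. Fill the gaps using Lemma~\ref{lem:coset}. The total length is at most $n+25A(N+1)2^k\leq51AN2^k$.
\end{proof}

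\begin{cor}\label{cor:notmorse}
Let $\xi$ be a quasigeodesic and let $\eta>0$. If $\xi$ has a $k$-narrow subpath of length at least $\eta2^k$ for infinitely many $k$, then $\xi$ is not Morse.
\end{cor}

\begin{proof}
For each large such $k$, choose a $k$-narrow subpath of length $2r$, where $r=\lfloor2^k\min\{\eta/2,1/(8\Lambda)\}\rfloor$. Apply Proposition~\ref{prop:upper} with $n=2r$, $N=1$, and $c$ the midpoint. Since $\xi$ is a quasigeodesic, $\rho$ is comparable to $r$. We obtain a $C$-detour of radius $r$ with $C$ independent of $k$, and Proposition~\ref{prop:morse} applies.
\end{proof}

\subsection{Lower bounds}
A \emph{positive line} is a path $\xi\colon\Z\to G$ with $\xi(j)^{-1}\xi(j+1)\in\{u,v\}$ for all $j$. Applying $\pi$ shows that it is a geodesic. Let $\ell_k(\xi)\in[0,\infty]$ be the supremum of the lengths of its $k$-narrow subpaths. Set $\epsilon=1/(400\Lambda)$.

\begin{prop}\label{prop:lower}
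Let $\xi$ be a positive line and $50\leq\rho\leq n$. Let $\sigma$ be a path from $\xi(-n)$ to $\xi(n)$ which stays $\rho$ away from $\xi(0)$. Then either $|\sigma|\geq\epsilon\rho^2$, or there is $k$ such that
\[
2^k\geq\epsilon\rho\qquad\text{and}\qquad|\sigma|\geq\epsilon\,2^k\Big(1+\frac{\rho}{\ell_k(\xi)+1}\Big).
\]
\end{prop}

\begin{proof}
Translate so that $\xi(0)=1$, and let $T=\lceil\rho/2\rceil$. Let $e(j)=3$ if the edge from $\xi(j)$ to $\xi(j+1)$ is labelled $u$, and $e(j)=4$ if it is labelled $v$.

\textbf{Crossing points.} The line $\xi$ projects to a geodesic in the Bass--Serre tree. So the projection of $\sigma$ crosses the edge from $\xi(j)B$ to $\xi(j+1)B$ for each $0\leq j<T$, and the first crossings occur in order. The $j$-th of them is an edge of $\sigma$ from $\xi(j)h_j$ to $\xi(j+1)\theta_{e(j)}(h_j)$, for some $h_j=[\omega_j,y_j]_0\in H_0$. We have $|h_j|\geq\rho-j\geq\rho/2$, so Lemma~\ref{lem:P}(2) gives
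\begin{equation}\label{eq:far}
\|h_j\|\geq\rho/50.
\end{equation}
For $0\leq j<T-1$, let $D_j=\|\theta_{e(j)}(h_j)^{-1}h_{j+1}\|$. Lemma~\ref{lem:norm}, applied to the subpaths between successive first crossings, gives $\sum_jD_j\leq\Lambda|\sigma|$.

If $\omega=(X,m)$, then $\wid(\omega^{-1})=\wid(\omega)$, and $\kappa(\omega,\omega^{-1})=\beta(X,X)$ has level at most $\wid(\omega)$. Since $e(j)\neq0$, it follows that
\begin{equation}\label{eq:D}
D_j=\max\{\wid(\omega_j),\ \wid(\omega_{j+1}),\ \lev(S_{e(j)}y_j+y_{j+1})\}.
\end{equation}

\textbf{Blocks.} Call the step from $j$ to $j+1$ \emph{cheap} if $D_j<\max\{\|h_j\|,\|h_{j+1}\|\}$. In that case \eqref{eq:D} shows that this maximum is the level $2^k$ of $y_j$ or of $y_{j+1}$. It also shows that exactly the same vectors $z_{k,i}$, $i\in\Z$, occur in $S_{e(j)}y_j$ and in $y_{j+1}$. In particular $\|h_j\|=\|h_{j+1}\|=2^k$.

Cut $\{0,\dots,T-1\}$ into \emph{blocks} at the steps which are not cheap. On each block $\|h_j\|$ is constant; call its value the \emph{weight} of the block. Consider a block $\{j_0,\dots,j_1\}$ with $j_1>j_0$. Its weight is some $2^k$, and some $z_{k,i}$ occurs in $y_{j_0}$. By induction, the basis vector with indices $k$ and $i+\lambda_k(\xi(j))-\lambda_k(\xi(j_0))$ occurs in $y_j$ for $j_0\leq j\leq j_1$. Since $y_j\in V_0$, the second index lies in $[0,m_k)$. So the subpath of $\xi$ from $j_0$ to $j_1$ is $k$-narrow, and the block has at most $\ell_k(\xi)+1$ elements.

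\textbf{Counting.} The weights of the blocks sum to at most $2\Lambda|\sigma|$. Indeed, if there are several blocks, then each is adjacent to a step which is not cheap, and the corresponding $D_j$ is at least its weight. Each step is used at most twice. If there is one block, then, as $h_0$ lies on $\sigma$, its weight is at most $\Lambda|h_0|\leq\Lambda(n+|\sigma|)\leq2\Lambda|\sigma|$.

The sizes of the blocks sum to $T$. So some block, of weight $w$ and size $b$, satisfies $wT/b\leq2\Lambda|\sigma|$. Since also $w\leq2\Lambda|\sigma|$, we obtain
\[
|\sigma|\geq\frac{w}{8\Lambda}\Big(1+\frac\rho b\Big).
\]
By \eqref{eq:far}, $w\geq\rho/50$. If $b=1$ this gives the first alternative. If $b>1$, then $w=2^k$ and $b\leq\ell_k(\xi)+1$, which gives the second.
\end{proof}

\begin{cor}\label{cor:lower}
For every $C$ there is $\eta>0$ with the following property. If a positive line $\xi$ has a $C$-detour of radius $n\geq1/\eta$, then there is $k$ with
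\[
\eta n\leq2^k\leq n/\eta\qquad\text{and}\qquad\ell_k(\xi)\geq\eta n.
\]
In particular, if $\ell_k(\xi)=o(2^k)$ then $\xi$ is Morse.
\end{cor}

\begin{proof}
Reparametrize so that the detour is at $0$, and apply Proposition~\ref{prop:lower} with $\rho=n/C$ and $|\sigma|\leq Cn$. For large $n$ the first alternative fails. The second gives $\epsilon n/C\leq2^k\leq Cn/\epsilon$ and $\ell_k(\xi)+1\geq\epsilon^2n/C^3$. The last assertion follows from Proposition~\ref{prop:morse}.
\end{proof}

\section{Prescribing the divergence}\label{sec:div}

Theorem~\ref{thmi:div} is a special case of the following formula, which also allows oscillating functions.

\begin{thm}\label{thm:formula}
Suppose that $(p_k,q_k)=(1,1)$ and $m_k\geq2$ for all $k$. Then the divergence of $G$ is equivalent to
\[
\Delta(r)=\min_{k\geq1,\ 2^k\geq r}\ 2^k\Big(1+\frac r{m_k}\Big).
\]
\end{thm}

\begin{proof}
We use $\delta=1/A$ and $\gamma=A$. Note that $\Delta$ is nondecreasing, and that $r\leq\Delta(r)\leq3r^2$ for $r\geq1$.

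\textbf{Upper bound.} Let $d(a,b)\leq n$ and $\rho=d(c,\{a,b\})$, and let $\sigma$ be a geodesic from $a$ to $b$. If $\sigma$ stays $\rho/2$ away from $c$, use $\sigma$ itself. Otherwise $2d(c,\sigma)<\rho\leq d(c,\sigma)+n$, so $d(c,\sigma)<n$. Every path of length at most $m_k-1$ is $k$-narrow, so $\sigma$ is a concatenation of at most $1+2n/m_k$ such paths. Applying Proposition~\ref{prop:upper} and minimizing over $k$ gives
\begin{equation}\label{eq:upper}
\Div(n)\leq51A\,\Delta(4\Lambda n).
\end{equation}

\textbf{Lower bound.} The line $\xi(j)=u^j$ has $\ell_k(\xi)=m_k-1$. For large $n$, Proposition~\ref{prop:lower} with $\rho=\delta n/2$ gives
\[
\Div(2n)\geq\epsilon\min\{\rho^2,\Delta(\epsilon\rho)\}=\epsilon\,\Delta(\epsilon\delta n/2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:div}]
The number $4^k/f(2^k)$ lies in $[1,2^k]$. Compute an integer $m_k\in[2,2^k]$ within a factor of $2$ of it, and let $(p_k,q_k)=(1,1)$. Up to a factor of $2$, $\Delta(r)$ is the minimum of
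\[
2^k+r\,\frac{f(2^k)}{2^k}\qquad(k\geq1,\ 2^k\geq r).
\]
Every term is at least $f(r)$, because $f(r)/r$ is nondecreasing. The first term has $2^k\leq2r$, so it is at most $2f(2r)$. Thus $\Delta\asymp f$, and we conclude by Theorems~\ref{thm:group} and~\ref{thm:formula}.
\end{proof}

\subsection{A small example}
The exponent $3/2$ can be realized without any embedding theorem. Let $N$ be the Heisenberg group, generated by $x,y$ with $z=x^{-1}y^{-1}xy$ central.

\begin{prop}\label{prop:heis}
The group $\langle N,u\mid u^{-1}xu=xz\rangle$ has divergence $r^{3/2}$.
\end{prop}

\begin{proof}
The map $u\mapsto y$ defines a $1$-Lipschitz retraction onto $N$, so $N$ is undistorted. It is wide, since it has an infinite cyclic central subgroup and is not virtually cyclic \cite[Section~6]{DS}. The whole group is one-ended, as in Theorem~\ref{thm:group}. In $N$ we have $|x^m|=|m|$, $|z^m|=O(\sqrt{|m|})$, and $|x^lz^m|\geq\sqrt{|m|}$.

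For the upper bound, it suffices as above to treat a geodesic $\sigma$ of length at most $n$ and a point $c$ with $d(c,\sigma)<n$. Multiply every vertex of $\sigma$ on the right by $x^{5n}$. The new vertices are at least $3n$ from $c$. Consecutive ones are $O(\sqrt n)$ apart, because $x^{-m}sx^m=sz^{-m}$ for $s\in\{y,u\}$. Join them by geodesics, which stay $2n$ away from $c$ when $n$ is large, and fill the gaps at the two ends by Lemma~\ref{lem:coset}. The total length is $O(n^{3/2})$.

For the lower bound, consider a path from $u^{-n}$ to $u^n$ which stays $\rho$ away from $1$. For $0\leq j<\rho/2$, its first crossing from $u^jN$ to $u^{j+1}N$ is an edge from $u^jx^{n_j}$ to $u^{j+1}x^{n_j}z^{n_j}$, with $|n_j|\geq\rho/2$. Between successive first crossings it travels at least $|x^{n_{j+1}-n_j}z^{-n_j}|\geq\sqrt{\rho/2}$. So its length is at least $(\rho/2-1)\sqrt{\rho/2}$.
\end{proof}

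\section{Cut-points and Morse geodesics}\label{sec:sep}

We prove Theorem~\ref{thmi:sep} by choosing four schedules. By Theorem~\ref{thm:group}, each of the resulting groups is finitely presented, one-ended, and strongly thick of order at most $1$. Each will satisfy (E), so its order of thickness is exactly $1$.

\subsection{A Morse element without acylindrical hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{thmi:sep}(1)]
Let $(p_k,q_k)=(1,1)$ and $m_k=k+1$. The line $j\mapsto u^j$ has $\ell_k=k$, so $u$ is Morse by Corollary~\ref{cor:lower}.

Given $g\in G$, fix a path from $1$ to $g$. It is $k$-narrow for all large $k$. By Lemma~\ref{lem:parallel}, $B\cap gBg^{-1}$ then contains some $z_{k,i}$ for each large $k$, and so is infinite. Since $B=K\times P$, Theorem~\ref{thm:osin} shows that $G$ is not acylindrically hyperbolic.
\end{proof}

\subsection{A Morse geodesic without Morse elements}

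\begin{proof}[Proof of Theorem~\ref{thmi:sep}(2)]
Let $m_k=k+1$. Let $(p_k,q_k)$ be a computable sequence with $|p_k|,|q_k|\leq k$ which takes each value in $\Z^2\setminus\{0\}$ infinitely often.

Suppose that $n\mapsto g^n$ is a quasigeodesic, and extend it to a periodic path $\xi$. Choose a nonzero $(p,q)\in\Z^2$ orthogonal to $\pi(g)$. The scalar product of $(p,q)$ with $\pi\circ\xi$ is bounded. So $\xi$ is $k$-narrow for all large $k$ with $(p_k,q_k)=(p,q)$. By Corollary~\ref{cor:notmorse}, $g$ is not Morse.

Now let $\xi$ be the positive line with $\xi(0)=1$ and $\pi(\xi(j))=(\lfloor j/\sqrt2\rfloor,\ j-\lfloor j/\sqrt2\rfloor)$. Then $|\lambda_k(\xi(j))-j\mu_k|\leq2k$, where
\[
\sqrt2\,\mu_k=(p_k-q_k)+\sqrt2\,q_k.
\]
The integer $(p_k-q_k)^2-2q_k^2$ is nonzero, and $|(p_k-q_k)-\sqrt2q_k|\leq4k$. Hence $|\mu_k|\geq1/(6k)$. It follows that $\ell_k(\xi)=O(k^2)$, and $\xi$ is Morse by Corollary~\ref{cor:lower}.
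\end{proof}

\subsection{Cut-points in every cone without Morse geodesics}
We will arrange that a path is hard to avoid at a given scale only if its image in $\Z^2$ is far from straight at nearby scales. A Lipschitz path can be far from straight at any one scale, but not at all scales. We use the following standard form of this fact; compare \cite{BJLPS,EFW}.

\begin{lem}[Quantitative differentiation]\label{lem:diff}
Let $\Phi\colon\R\to\R^2$ be $1$-Lipschitz, and let $b,k_0\geq1$ be integers. There are an integer $k\in[k_0+b,\ k_0+b4^b]$ and an interval $I$ of length $2^k$, with integer endpoints, on which $\Phi$ is within $2^{k-b+1}$ of a $1$-Lipschitz affine map.
\end{lem}

\begin{proof}
Work on $[0,2^{k_0+b4^b}]$ with normalized Lebesgue measure. Let $E_k$ be the step function whose value on each dyadic interval of length $2^k$ is the average of $\Phi'$ over that interval. The $4^b$ functions $E_{k-b}-E_k$, for $k=k_0+b,k_0+2b,\dots,k_0+b4^b$, are orthogonal in $L^2$. Their squared norms sum to at most $\|\Phi'\|_2^2\leq1$, so one of them has norm at most $2^{-b}$.

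For this $k$, the average of $|E_{k-b}-E_k|$ over some dyadic interval $I$ of length $2^k$ is at most $2^{-b}$. Subtract from $\Phi$ the affine map agreeing with it at the ends of $I$. The difference has norm at most $2^{k-b}$ at each multiple of $2^{k-b}$ in $I$. It is $2$-Lipschitz, so it has norm at most $2^{k-b+1}$ throughout $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:sep}(3)]
For $M\geq2$, let $n_M=(2M+1)^2-1$ be the number of nonzero integer vectors $(p,q)$ with $|p|,|q|\leq M$. Let $b_M$ be the least integer with $2^{b_M}\geq32M^22^{n_M}$. Divide the positive integers into consecutive intervals $J_2,J_3,\dots$, where $J_M$ has $b_M4^{b_M}+1$ elements. As $k$ runs through $J_M$, let $(p_k,q_k)$ run cyclically through those $n_M$ vectors, and let $m_k=\lceil2^k/M\rceil$.

\textbf{No quasigeodesic is Morse.} Let $\xi$ be a quasigeodesic, and let $\Phi$ be the piecewise linear extension of $\pi\circ\xi$. Fix $M$. Apply Lemma~\ref{lem:diff} with $b=b_M$ and $k_0=\min J_M$. We obtain $k\in J_M$, an interval $I$, and an affine map with velocity $(\nu_1,\nu_2)$, where $|\nu_1|,|\nu_2|\leq1$.

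There is a nonzero integer vector $(p,q)$ with $|p|,|q|\leq M$ and $|p\nu_1+q\nu_2|\leq1/M$. This is clear if the velocity is zero. Otherwise, apply Dirichlet's approximation theorem to whichever of $\nu_1/\nu_2$ and $\nu_2/\nu_1$ lies in $[-1,1]$. Since $k-n_M\geq k_0$, we have $(p,q)=(p_{k'},q_{k'})$ for some $k'\in J_M$ with $k-n_M<k'\leq k$. On a subinterval of $I$ of length $2^{k'-2}$, the function $\lambda_{k'}\circ\xi$ varies by at most
\[
\frac{2^{k'-2}}M+2\cdot2M\cdot2^{k-b_M+1}\ \leq\ 2^{k'}\Big(\frac1{4M}+8M2^{n_M-b_M}\Big)\ \leq\ \frac{2^{k'}}{2M}\ <\ m_{k'}.
\]
So $\xi$ has a $k'$-narrow subpath of length $2^{k'}/4$. As $M$ was arbitrary, Corollary~\ref{cor:notmorse} shows that $\xi$ is not Morse.

\textbf{Every cone has a cut-point.} For $r\in\N$, let $M(r)$ be the least $M$ such that $2^k\geq\sqrt r$ for some $k\in J_M$. Then $M(r)\to\infty$, so $a(r)=\lceil r/\sqrt{M(r)}\rceil$ is $o(r)$. Let $\xi_r$ be the positive line with $\xi_r(0)=1$ whose label is periodic with period $u^{a(r)}v^{a(r)}$. Every subpath of length $3a(r)$ contains both $u^{a(r)}$ and $v^{a(r)}$, so every $\lambda_k$ varies by at least $a(r)$ on it. Hence
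\begin{equation}\label{eq:stairs}
\ell_k(\xi_r)<3a(r)\qquad\text{whenever }m_k\leq a(r).
\end{equation}

Fix $C$, and suppose that $\xi_r$ has a $C$-detour of radius $r$, where $r$ is large. Corollary~\ref{cor:lower} gives $k$ with $\eta r\leq2^k\leq r/\eta$ and $\ell_k(\xi_r)\geq\eta r$, where $\eta$ depends only on $C$. For large $r$ we have $2^k\geq\sqrt r$, and therefore
\[
m_k\leq\Big\lceil\frac r{\eta M(r)}\Big\rceil\leq a(r).
\]
Now \eqref{eq:stairs} gives $\eta r<3a(r)$, which fails for large $r$. So Lemma~\ref{lem:cones}(1) applies to every scaling sequence.
\end{proof}

\subsection{Cut-points in some cones only}

\begin{proof}[Proof of Theorem~\ref{thmi:sep}(4)]
Let $(p_k,q_k)=(1,1)$. For $4^j\leq k<4^{j+1}$, let $m_k=2^k$ if $j$ is even and $m_k=2$ if $j$ is odd. Set $r_j=2^{2\cdot4^j}$. If $2^k$ is within a fixed factor of $r_j$ and $j$ is large, then $4^j\leq k<4^{j+1}$.

Along even $j$, inequality \eqref{eq:upper} therefore gives $\Div(Cr_j)=O(r_j)$ for each $C$. By Lemma~\ref{lem:cones}(2), the cones with scaling sequence $(r_{2j})$ have no cut-points.

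Along odd $j$, the line $n\mapsto u^n$ has $\ell_k=1$ for all such $k$. By Corollary~\ref{cor:lower}, for each $C$ it has a $C$-detour of radius $r_j$ for only finitely many odd $j$. By Lemma~\ref{lem:cones}(1), the cones with scaling sequence $(r_{2j+1})$ have cut-points.
\end{proof}

Strongly thick groups have polynomially bounded divergence, so our method says nothing about the other end of the spectrum.

\begin{question}
Is there a finitely presented group whose divergence is superpolynomial and subexponential?
\end{question}

\end{document}
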